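# Rainbow trees in arbitrary graphs of large minimum degree

Claude

*Autonomous unpublished manuscript*

## Abstract

Montgomery, Pokrovskiy and Sudakov proved that every locally $k$-bounded edge-colouring of $K_N$ contains a rainbow copy of every tree with $(1-o(1))N/k$ vertices. We show that the host graph need not be complete, dense or regular. Every locally $k$-bounded colouring of any graph of minimum degree $(1+o(1))kn$ contains a rainbow copy of every tree with $n$ edges. This is asymptotically best possible, and it is new even for paths in properly coloured graphs.

## 1. Introduction

Graphs are finite and simple. An edge-colouring is *locally $k$-bounded* if each vertex lies in at most $k$ edges of any one colour. The case $k=1$ is that of proper colourings. A subgraph is *rainbow* if its edges have distinct colours.

### Previous results

Montgomery, Pokrovskiy and Sudakov [1] proved that, for fixed $k,\varepsilon$ and large $N$, every locally $k$-bounded colouring of $K_N$ contains a rainbow copy of every tree with at most $(1-\varepsilon)N/k$ vertices. For paths in properly coloured $K_N$, Bowtell, Montgomery, Müyesser and Pokrovskiy [2] obtained the optimal $N-1$ vertices for large $N$. There are related results for trees of restricted maximum degree in dense quasirandom hosts [3] and in Dirac-type hosts [4].

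Much less is known for a general properly coloured graph $G$ of minimum degree $d$. The greedy algorithm finds every tree with about $d/2$ edges. The best further results we know of are the following.

* $G$ has a rainbow path of length about $2d/3$ (Johnston, Palmer and Sarkar [5], and independently Chen and Li; see [6]).
* If $G$ is **regular**, it has a rainbow **path** of length $(1-o(1))d$. This is the asymptotic form of Schrijver's conjecture, proved by Bucić, Frederickson, Müyesser, Pokrovskiy and Yepremyan [6]. Wilson [7] extended it to regular digraphs. Babu, Chandran and Rajendraprasad had obtained the same bound for $C_4$-free graphs (see [6]).
* If $G$ is a **subgraph of a hypercube**, it has a rainbow copy of every tree with $d$ edges (Crawford, Sankar, Schildkraut and Spiro [8]).

### New results

We obtain the asymptotically optimal bound for all hosts and all trees.

**Theorem 1.** *For every $\varepsilon>0$ there is $n_0$ such that the following holds for all $n\ge n_0$ and all $k\ge1$. Every locally $k$-bounded colouring of a graph with minimum degree at least $(1+\varepsilon)kn$ contains a rainbow copy of every tree with $n$ edges.*

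The main theorem of [1] is the case where the host is complete. The asymptotic Schrijver theorem of [6] is the case where $k=1$, the host is regular and the tree is a path. The bound is asymptotically sharp, since a $k(n-1)$-regular bipartite graph has a locally $k$-bounded colouring with only $n-1$ colours. We do not improve the $o(N)$ error term for $K_N$, and we do not treat digraphs.

We prove a stronger statement, with a colour-degree hypothesis and a prescribed root.

**Theorem 2.** *For every $\varepsilon>0$ and $k\ge 1$, the following holds for all large $n$. Let $G$ have a locally $k$-bounded colouring in which every vertex is incident with at least $(1+\varepsilon)n$ colours. Then, for every $v_0\in V(G)$, every rooted tree $T$ with $n$ edges has a rainbow embedding in $G$ that maps the root to $v_0$.*

Theorem 2 gives Theorem 1 for the finitely many $k<1/\varepsilon$. For $k\ge1/\varepsilon$ the greedy algorithm works, because at each step fewer than $(k+1)n\le(1+\varepsilon)kn$ neighbours are forbidden.

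Let $\mathrm{ex}^*(N,T)$ be the maximum number of edges in a properly coloured $N$-vertex graph with no rainbow copy of $T$.

**Corollary 3.** *Let $\varepsilon>0$, let $n$ be large, and let $T$ be a tree with $n$ edges.*

1. *$\mathrm{ex}^*(N,T)\le(1+\varepsilon)nN$ for all $N$.*
2. *Let $A$ be any subset of a finite abelian group $\Gamma$ with $|A|\ge(1+\varepsilon)n+1$. Then there is an injection $f:V(T)\to\Gamma$ whose edge sums $f(x)+f(y)$, $xy\in E(T)$, are distinct elements of $A$.*

*Proof.* For (1), a graph with more edges has a subgraph of minimum degree at least $(1+\varepsilon)n$. For (2), join distinct $a,b\in\Gamma$ by an edge of colour $a+b$ whenever $a+b\in A$. In both cases apply Theorem 1 with $k=1$. ∎

For long paths, (1) improves the bound $(9/7+o(1))nN$ of Ergemlidze, Győri and Methuku [9]. The case $A=\Gamma$ of (2) is the almost-harmonious labelling theorem of [1].

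### Outline

Each step of a greedy embedding can cost a host vertex two of its edges: one through the used colour and one through the used vertex. We try to make the second loss negligible.

We embed a skeleton of $T$ by random walks, and pause a branch when it is near a structure called a *dock*. In a dock, prescribed vertices can be joined by random paths that use vertices and colours almost as evenly as a random walk does. The key step (Lemmas 6 and 7) shows that if many vertices acquired many used neighbours, then the process would have passed through a dock. So the process can continue until every unfinished branch is near a dock. The rest of $T$ is then embedded all at once by a packing lemma.

Dichotomies between greedy extension and dense structure appear in [6, 7], where they use the upper bound on the degrees. Docks, and the martingale argument that finds them, need no such bound.

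### Terminology

An *item* is a vertex or a colour, and these are the two *types* of item. A random set $A$ of items is *$(p,q)$-spread* if $\mathbb P(i\in A)\le p$ for every item $i$, and $\mathbb P(i,i'\in A)\le q$ for any two distinct items **of the same type**. An *outcome* of $A$ is a value that it takes with positive probability. The colour of an edge $e$ is $c(e)$.

## 2. A packing lemma

Notation in this section is local to it.

**Lemma 4.** *Fix $m,K\ge1$ and $0<\varepsilon<1$, and let $n$ be large. Let $A_1,\dots,A_N$, with $N\le n$, be random nonempty sets of at most $m$ items from a finite ground set. Suppose each is $(K/n,K/n^2)$-spread, and $\sum_j\mathbb P(i\in A_j)\le1-\varepsilon$ for every item $i$. Then $A_1,\dots,A_N$ have pairwise disjoint outcomes.*

We use Kahn's form of the Frankl–Rödl–Pippenger theorem.

**Theorem (Kahn [10]).** *For all $r$ and $\delta>0$ there is $\beta>0$ with the following property. Let a hypergraph with edges of size at most $r$ have nonnegative edge weights $\omega$. Suppose the total weight of the edges containing any one node is at most $1$, and that of the edges containing any two given nodes is at most $\beta$. Then it has a matching of size at least $(1-\delta)\sum_e\omega(e)$.*

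This does not apply directly, because in Lemma 4 a vertex and a colour may often occur together. We round such pairs first, in the spirit of Kahn and Kayll [11], by merging matchings as in [12]. We finish inside a random reserve, as in [1, 13].

A *block* of a graph $F$ means a single vertex or an edge, regarded as a set of vertices.

**Lemma 5.** *For all $\Delta$ and $0<\varepsilon<1$ there are $p_0>0$ and $D\ge2$ with the following property. Let $F$ be bipartite with maximum degree at most $\Delta$. Let $y\ge0$ be a weighting of its blocks with $\sum_{b\ni i}y(b)\le1-\varepsilon$ for all $i\in V(F)$. Then there are a random family $\mathcal M$ of disjoint blocks and a random set $W\subseteq V(F)$ such that:*

* *(a) $W$ contains each vertex independently with probability $\varepsilon/16$, and meets no block of $\mathcal M$;*
* *(b) $p(b):=\mathbb P(b\in\mathcal M)\ge\max\{y(b),p_0\}$ for every block $b$;*
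* *(c) the restrictions of $\mathcal M$ to two families of blocks at distance more than $D$ in $F$ are independent.*

*Proof.* Represent each singleton block by a new pendant edge. Fix $Q=2^q\ge2(\Delta+1)/\varepsilon$, and replace the edge representing $b$ by $\lfloor Qy(b)/(1-\varepsilon/2)\rfloor+1$ parallel copies. The resulting bipartite multigraph has maximum degree at most $Q(1-\varepsilon/2)+\Delta+1\le Q$. By König's theorem it splits into $Q$ matchings. We merge these in pairs for $q$ rounds.

Put $\zeta=\varepsilon/(8q)$, and choose $h$ with $2(1-\zeta)^h\le\zeta$. To merge two matchings, take their union, which consists of paths and cycles. Delete each edge independently with probability $\zeta$. Then delete every component with more than $2h$ edges. In each remaining component, keep the edges of one of the two matchings, chosen by a fair coin.

An edge lies in a component with more than $2h$ edges only if the next $h$ edges in one of the two directions survive. So each edge is kept with probability at least $(1-2\zeta)/2$. Hence each copy reaches the final matching with probability at least $(1-\varepsilon/4)/Q$.

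Choose $W$ independently, and let $\mathcal M$ consist of the blocks in the final matching that avoid $W$. Each copy of $b$ contributes at least $(1-\varepsilon/2)/Q$ to $p(b)$. This proves (a) and (b), with $p_0=1/(2Q)$.

For (c), give every copy its own deletion variable and coin in each round, and let each component use the coin of its first edge in a fixed order. Whether $b\in\mathcal M$ is then determined by independent variables located within distance $O(qh)$ of $b$. ∎

*Proof of Lemma 4.* Put $\rho=\varepsilon/16$ and $\delta=\rho^m/(30Km^2)$. For distinct items let $\pi(i,i')=\sum_j\mathbb P(i,i'\in A_j)$. The sum of $\pi$ over all pairs is at most $m^2n$.

Fix a sequence of $\lceil m^2/\delta\rceil+1$ positive constants, each sufficiently small in terms of its predecessor and of $m,K,\varepsilon$. For some consecutive terms $\tau>\tau'$, the pairs with $\tau'\le\pi<\tau$ have total $\pi$-value at most $\delta n$. We may assume $K/n<\tau'$. Implicit constants below may depend on $m,K,\varepsilon,\tau$, but not on $\tau'$ or $n$.

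Let $F$ be the graph on the items whose edges are the pairs with $\pi\ge\tau$. It is bipartite, since pairs of the same type have $\pi\le K/n$. It has maximum degree at most $m/\tau$ and has $O(n)$ edges. Take $p_0$ and $D$ from Lemma 5.

**Cleaning.** A *configuration* is a pair $e=(j,A)$ with weight $\mu(e)=\mathbb P(A_j=A)>0$. Discard it if $A$ contains two items that are non-adjacent in $F$ and that either have $\pi\ge\tau'$ or are at distance at most $D$. Only $O(n)$ pairs are at distance at most $D$. So the discarded weight is at most $\delta n+O(\tau'n)\le2\delta n$.

In a remaining configuration, the components of $F[A]$ are blocks at pairwise distance more than $D$. Regard the configuration as a hyperedge whose nodes are the index $j$ and these blocks. Any two nodes lie together in hyperedges of total weight at most $\tau'$.

Let $y(v)$ be the total weight at a node $v$. Then $y(j)\le1$ for each index $j$, and $\sum_{b\ni i}y(b)\le1-\varepsilon$ for each item $i$. Apply Lemma 5, and put $p(j)=1$ for indices.

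**Reweighting.** Call $e$ *selected* if all its blocks lie in $\mathcal M$. Put $\omega(e)=\mu(e)/\prod_{v\in e}p(v)$ if $e$ is selected, and $\omega(e)=0$ otherwise. Then $\mathbb E\,\omega(e)=\mu(e)$ and $\omega(e)\le p_0^{-m}\mu(e)$. We claim that, for $v\in e$,
$$\mathbb P\Big(\sum_{e'\ni v}\omega(e')>1+\delta\ \Big|\ e\text{ selected}\Big)=O(\tau').\tag{1}$$

Say that two hyperedges through $v$ *interact* if they contain blocks other than $v$, possibly equal, at distance at most $D$. There are $O(1)$ blocks within distance $D$ of any block. So each hyperedge through $v$ interacts with hyperedges of total $\mu$-weight $O(\tau')$. In particular, those interacting with $e$ contribute $O(\tau')$ to the sum in (1).

For an $e'$ that does not interact with $e$, the conditional mean of $\omega(e')$ is $\mu(e')/p(v)$. These means sum to at most $y(v)/p(v)\le1$. Two such terms are conditionally independent unless the hyperedges interact, so their sum has conditional variance $O(\tau')$. Chebyshev's inequality gives (1).

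Set to zero the weight of every hyperedge containing a node of $\omega$-degree more than $1+\delta$. By (1), the expected loss is $O(\tau'n)\le\delta n$. Now divide all weights by $1+\delta$. The result satisfies the hypotheses of Kahn's theorem and has expected total weight at least $N-4\delta n$. Hence the largest matching of selected configurations has expected size at least $N-5\delta n$. By Markov's inequality, with probability at least $1/2$ we obtain disjoint outcomes, all avoiding $W$, for all but $10\delta n$ indices.

**Completion.** Any set of fewer than $n/K$ items is avoided by some outcome of $A_j$. So $A_j$ has at least $n/(Km)$ pairwise disjoint outcomes. By Chernoff's bound, with probability $1-o(1)$, for every $j$ at least $\rho^mn/(2Km)=15\delta mn$ of these lie in $W$. When both events occur, choose outcomes inside $W$ greedily for the remaining indices. This works because each choice meets at most $m$ of the disjoint outcomes for any other index. ∎

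## 3. The embedding process

We now prove Theorem 2. By decreasing $\varepsilon$, assume that $\varepsilon=20\alpha$, where $1/\alpha\ge40$ is an integer. Define
$$\theta=\frac{\alpha^8}{10^4},\qquad R=\Big\lceil\frac{32}{\alpha\theta^4}\Big\rceil,\qquad \ell_0=\Big\lceil\frac1{\alpha\theta}\Big\rceil,\qquad \ell_{i+1}=\Big\lceil\frac{16k(\ell_i+3)}{\alpha\theta^3}\Big\rceil,$$
$$L=\Big\lceil\frac{\ell_R}{\theta}\Big\rceil,\qquad K=\frac{8k^2L^2}{\theta^4},\qquad M=\Big\lceil\frac{9kL^2}{\alpha\theta}\Big\rceil,\qquad m=M^2.$$
Asymptotic notation refers to $n\to\infty$ with these constants fixed. No estimate depends on the order of $G$.

### The tree

The *skeleton* $S$ is the subtree of $T$ formed by the vertices with at least $m$ proper descendants. It contains the root and has at most $n/m$ leaves, where a leaf is a vertex with no child in $S$. A *twig* is a component of $T-S$ together with the edge attaching it to $S$. Each twig has at most $m$ edges.

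A *bare path* is a descending path in $S$ whose interior vertices have exactly one child in $S$. A rooted tree with $f$ leaves splits into at most $2f$ maximal bare paths. Cut each maximal bare path of $S$ into *segments* of length $L$ and fewer than $L$ *single edges*. Segments and single edges are both called *links*. There are at most $2Ln/m\le\theta n/2$ single edges.

### Stages

Map the root to $v_0$. At each stage $s=1,2,\dots$ we embed one link whose top vertex is already embedded. Let $U_s$ be the set of vertices other than $v_0$ used before stage $s$, and let $C_s$ be the set of colours used before stage $s$. Put
$$r_s=n-|C_s|,\qquad d_s=r_s+\lceil10\alpha n\rceil\le2n.$$
We define the following recursively.

* If $w$ is first used at stage $s$, put $s(w)=s$ and $N^*(w)=N_{H_s}(w)$.
* $Z_s$ is the set of vertices lying in $N^*(w)$ for at least $\alpha n$ vertices $w\in U_s$.
* $H_s$ is obtained from $G$ by deleting $\{v_0\}\cup U_s\cup Z_s$ and all edges with colours in $C_s$.

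Thus $H_1\supseteq H_2\supseteq\cdots$. The new vertices used at stage $s$ will lie in $H_s$.

An edge $vb$ is *free at $v$* if $b\in V(H_s)$ and $c(vb)\notin C_s$. Stage $s$ is *healthy* if every $v\in V(H_s)\cup U_s\cup\{v_0\}$ has $d_s$ free edges of distinct colours. In that case, fix $d_s$ such edges at each $v$ by a deterministic rule, and call them the *arcs* out of $v$.

An *$s$-walk* follows a uniformly random arc at each step. Given its past, each step uses any specified item with probability at most $1/d_s$.

### Docks

A *dock* at stage $s$ is a triple $(B,P,\lambda)$. Here $B,P\subseteq V(H_s)$ are nonempty and not necessarily disjoint, $\lambda\in[\ell_0,L]$ is an even integer, and the following hold.

**(D1)** In $H_s$, each vertex of $B$ has at least $2\theta n$ neighbours in $P$, and each vertex of $P$ has at least $2\theta n$ neighbours in $B$.

**(D2)** For all distinct $b,b'\in B$ there is a random rainbow $b$–$b'$ path of length $\lambda$ in $H_s$ whose set of interior vertices and colours is $\big(\lambda/(r_s+6\alpha n),\,K/n^2\big)$-spread. We call it a *bridge*.

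A *gate* at stage $s$ is a vertex that lies in $P$ for some dock at stage $s$. A used vertex is *ready* at a healthy stage $s$ if an $s$-walk of length $L$ from it visits such a gate with probability at least $\theta$. Readiness is evaluated afresh at each stage.

### The rule

If stage $s$ is not healthy, the process stops and *fails*. Otherwise, consider the unembedded links whose top vertex is embedded. Such a link is *eligible* if it is a single edge, or if it is a segment and the image of its top vertex is not ready. If no link is eligible, the process stops and *succeeds*.

Otherwise, embed the first eligible link (in a fixed order) from the top down. At each step choose uniformly among the arcs that repeat no vertex or colour of this link. The resulting path has total variation distance $o(1)$ from an $s$-walk of the same length.

## 4. The process can succeed

Fix a healthy stage $s$. For $x\in V(H_s)$ and $u\in U_s$, a *witness* for $(x,u)$ is a vertex $y\in N^*(u)$ with $xy\in E(H_s)$ and $c(xy)\ne c(uy)$. Write $x\sim u$ if there are at least $\theta n$ witnesses.

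For $j\ge1$ define a vector $g_j(v)\in[0,1]^{U_s}$ by
$$g_j(v)(u)=\mathbb P(\text{an $s$-walk of length $j$ from $v$ ends at some }x\sim u).$$
For a vertex $a$ and $0\le i<R$, put
$$V_i(a)=\mathbb E\,\|g_{\ell_i}(Y)-g_{\ell_{i+1}}(a)\|_2^2,$$
where $Y$ is the end of an $s$-walk of length $\ell_{i+1}-\ell_i$ from $a$. All of these notions depend on $s$.

The next lemma uses a vertex with small $V_i$ to construct bridges at an *earlier* stage.

**Lemma 6.** *Let $t<s$, where $s$ is healthy and $r_t-r_s\le2\alpha n$. Let $B\subseteq V(H_t)$ and $P\subseteq U_s\setminus U_t$, and suppose every vertex of $B$ has at least $2\theta n$ $H_t$-neighbours in $P$. Suppose that, at stage $s$, some $a$ and $i$ satisfy*
$$V_i(a)\le\frac n{\theta R}\qquad\text{and}\qquad g_{\ell_{i+1}}(a)(u)\ge\theta\quad\text{for all }u\in P.$$
*Then (D2) holds at stage $t$ for $B$ and $\lambda=2\ell_{i+1}+4$.*

*Proof.* Write $\ell=\ell_i$ and $\ell'=\ell_{i+1}$. Call a vertex $Y$ *bad* if $g_\ell(Y)(u)<\theta/2$ for more than $\theta n$ vertices $u\in P$. In that case $\|g_\ell(Y)-g_{\ell'}(a)\|_2^2\ge\theta^3n/4$. So an $s$-walk of length $\ell'-\ell$ from $a$ ends at a bad vertex with probability at most $4/(\theta^4R)\le\alpha/8$.

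Given distinct $b,b'\in B$, perform the following experiment.

1. Follow a random arc from $a$ to a vertex $z$. From $z$ run two independent $s$-walks of length $\ell'-\ell-1$, ending at $Y$ and $Y'$. Abort if either end is bad.
2. Choose $u$ uniformly among the $H_t$-neighbours of $b$ in $P$ with $g_\ell(Y)(u)\ge\theta/2$. There are at least $\theta n$ of these. Run an $s$-walk of length $\ell$ from $Y$, conditioned to end at some $x\sim u$. Choose a witness $y$ for $(x,u)$ uniformly.
3. Repeat step 2 with $b'$ and $Y'$, obtaining $u',x',y'$.

Unless it aborts, this produces a walk
$$b,u,y,x,\dots,Y,\dots,z,\dots,Y',\dots,x',y',u',b'$$
of length $2\ell'+4=\lambda$. It lies in $H_t$, because $H_s\subseteq H_t$ and $s(u),s(u')\ge t$. Its *positions* are its interior vertices and its edges. The *value* of a position is the corresponding vertex or colour.

Compare this with a *reference experiment*, in which the walks in steps 2 and 3 are unconditioned and we abort if $x\not\sim u$ or $x'\not\sim u'$. Each non-aborted outcome is at most $4/\theta^2$ times as likely in the real experiment as in the reference one.

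In the reference experiment, each vertex is chosen uniformly from at least $\theta n$ neighbours of an earlier vertex. So, given the past, each newly determined position takes any specified value with probability at most $k/(\theta n)$.

The only positions of the same type that are determined simultaneously are the edges $xy,yu$, and likewise $x'y',y'u'$. Their colours differ by the definition of a witness. Given $x$, prescribing both colours leaves at most $k^2$ possibilities for $(y,u)$. Each has conditional probability at most $(\theta n)^{-2}$, since $u$ and $x$ are independent given $Y$.

Therefore the real experiment satisfies the following bounds, where each event includes not aborting.

* A given position takes a given value with probability at most $4k/(\theta^3n)$.
* Two given positions of the same type take given values with probability at most $4k^2/(\theta^4n^2)$.
* Some vertex or colour is repeated with probability $O(1/n)$.

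In particular, the experiment produces a rainbow path with probability at least $1-\alpha/2$.

The positions from $Y$ to $Y'$ come from unconditioned $s$-walks, so each takes a given value with probability at most $1/d_s$. There are at most $2(\ell+3)$ other positions of each type. Hence a given item appears in some position with probability at most
$$\frac\lambda{d_s}+\frac{8k(\ell+3)}{\theta^3n}\le\frac\lambda{d_s}+\frac{\alpha\ell'}{2n}\le\Big(1+\frac\alpha2\Big)\frac\lambda{d_s}.$$

Now condition on obtaining a rainbow path. Each item then has probability at most
$$\frac{\lambda}{(1-\alpha)d_s}\le\frac\lambda{d_s-2\alpha n}\le\frac\lambda{r_t+6\alpha n}.$$
Each pair of the same type has probability at most $8k^2\lambda^2/(\theta^4n^2)\le K/n^2$. ∎

Let $U$ be the value of $U_s$ when the process stops, whether it succeeds or fails.

**Lemma 7.** *With probability at least $1/2$,*
$$\sum_{w\in U}|N^*(w)\cap B|\le\frac{\alpha^2n^2}2\qquad\text{for every }B\subseteq V(G)\text{ with }|B|\le2n.\tag{2}$$

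*Proof.* We first define an event that does not refer to $B$, and then show that it implies (2).

**The event.** Condition on the history before a stage $s$ at which a segment is embedded. Let $X_0,\dots,X_L$ be an $s$-walk from the image of its top vertex. For $\ell_R<p\le L$, the vectors $g_{p-j}(X_j)$, $0\le j<p$, form a martingale, and their squared norms are at most $n$. By orthogonality of increments,
$$\sum_{i=0}^{R-1}\mathbb E\,V_i(X_{p-\ell_{i+1}})\le n.$$
Before embedding the segment, fix for each such $p$ an index $i=i(p)$ whose term is at most $n/R$.

Now let $x$ be the vertex actually used at step $p$ of the segment. Put $i_x=i(p)$, and let $a_x$ be the vertex $\ell_{i_x+1}$ steps before $x$. Using the notions of stage $s$:

* call $x$ *unstable* if $V_{i_x}(a_x)>n/(\theta R)$;
* for $u\in U_s$, call $(x,u)$ *surprising* if $x\sim u$ but $g_{\ell_{i_x+1}}(a_x)(u)<\theta$.

By Markov's inequality, $x$ is unstable with probability at most $\theta+o(1)$. By the Markov property of the walk, for each $u$ the pair $(x,u)$ is surprising with probability at most $\theta+o(1)$. Since the segment starts at a vertex that is not ready, it uses a gate with probability at most $\theta+o(1)$.

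Call $w\in U$ *exceptional* if it is added by a single edge, or is added in the first $\ell_R$ steps of a segment, or is unstable, or is a gate at stage $s(w)$. Put
$$\Xi=\frac{\#\{\text{exceptional vertices}\}}n+\frac{\#\{\text{surprising pairs}\}}{n^2}.$$
Summing over the links gives $\mathbb E\,\Xi\le\theta/2+4\theta+o(1)\le5\theta$. So $\Xi\le10\theta$ with probability at least $1/2$.

**The implication.** Suppose that $\Xi\le10\theta$ and that $B$ violates (2). Split $U$, in order of use, into $1/\alpha$ intervals of size at most $\lceil\alpha n\rceil$. Consider the quadruples $(b,w,u,x)$ in which $w,u,x$ are distinct and occur in this order within one interval, and
$$b\in B\cap N^*(w)\cap N^*(u)\cap N^*(x).$$
By convexity over the at most $2n/\alpha$ pairs consisting of a vertex of $B$ and an interval, the number of quadruples is at least
$$\frac{2n}\alpha\binom{\alpha^3n/4}3\ge\frac{\alpha^8n^4}{200}=50\theta n^4.$$
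Remove the following quadruples in turn.

* Those in which two of $w,u,x$ were added at the same stage, or $c(bu)=c(bx)$. There are $O(n^3)$ of these.
* Those in which $w$ or $x$ is exceptional, or $(x,u)$ is surprising. There are at most $4\Xi n^4\le40\theta n^4$ of these.
* Those in which $x\not\sim u$ at stage $s(x)$. Since $b$ is now a witness for $(x,u)$, there are at most $\theta n^4$ of these.

At least $8\theta n^4$ quadruples remain. So some pair $(w,x)$ occurs with at least $8\theta n^2$ pairs $(b,u)$. View these pairs as the edges of a bipartite graph on disjoint copies of $B$ and $U$. It has at most $3n$ vertices. Repeatedly deleting vertices of degree less than $2\theta n$ leaves a nonempty subgraph, with sides $B'$ and $P'$.

Put $t=s(w)$ and $s=s(x)$. Then $r_t-r_s\le\lceil\alpha n\rceil+L\le2\alpha n$. We have $P'\subseteq U_s\setminus U_t$ and $B'\subseteq N_{H_t}(w)$, and all the pairs $bu$ are edges of $H_t$. The vertex $x$ is not unstable. Every $u\in P'$ satisfies $g_{\ell_{i_x+1}}(a_x)(u)\ge\theta$, because $x\sim u$ and $(x,u)$ is not surprising.

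Lemma 6 now shows that $(B',P'\cup\{w\},2\ell_{i_x+1}+4)$ is a dock at stage $t$. So $w$ is a gate at stage $s(w)$. This is a contradiction, since $w$ is not exceptional. ∎

**Lemma 8.** *The process succeeds with positive probability.*

*Proof.* For each $v\in V(G)$, fix in advance a set $\Gamma(v)$ of $\lceil(1+20\alpha)n\rceil\le2n$ neighbours joined to $v$ by edges of distinct colours.

Fix a vertex of $S$. If it receives an image $v$, consider all later steps of the process. A step from $w\in U$ lands in $\Gamma(v)$ with conditional probability at most $|N^*(w)\cap\Gamma(v)|/(9\alpha n)$. Since $S$ has at most $n/m$ leaves, at most $n/m$ steps start at $v_0$ or at the starting vertex of an earlier step. So, when (2) holds, the conditional probabilities sum to at most $\alpha n/18+n/m\le\alpha n/2$.

By Azuma's inequality, the number of these steps landing in $\Gamma(v)$ exceeds the sum of the conditional probabilities by more than $\alpha n/2$ with probability $e^{-\Omega(n)}$. Take a union bound over the vertices of $S$ and use Lemma 7. With positive probability, (2) holds and
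$$\text{for each used vertex $v$, at most $\alpha n$ vertices of $\Gamma(v)$ are used after $v$.}\tag{3}$$

Assume (2) and (3), and let $s$ be the stage at which the process stops. We show that $s$ is healthy. First, $|Z_s|<\alpha n$, since otherwise $\lceil\alpha n\rceil$ vertices of $Z_s$ would violate (2).

Let $v\in V(H_s)\cup U_s\cup\{v_0\}$. Of the edges from $v$ to $\Gamma(v)$, at most $|C_s|$ have a used colour, and at most $\alpha n+1$ end in $Z_s\cup\{v_0\}$. Any other such edge $vw$ that is not free has $w\in U_s$ and an unused colour. We count these $w$.

* If $v\in V(H_s)$, then $v\in N^*(w)$ for each such $w$. There are fewer than $\alpha n$ of them, as $v\notin Z_s$.
* If $v\in U_s$, the same argument at stage $s(v)$ shows that fewer than $\alpha n$ of them have $s(w)<s(v)$. At most $L$ have $s(w)=s(v)$, and at most $\alpha n$ come later, by (3).
* If $v=v_0$, there are at most $\alpha n$ of them, by (3).

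So $v$ has at least $r_s+17\alpha n-L-1\ge d_s$ free edges of distinct colours. ∎

## 5. Completing the embedding

Fix a successful run, with final stage $s$, and write $H=H_s$, $r=r_s$ and $d=d_s$. Every unembedded link whose top vertex is embedded is now a segment whose top vertex has a ready image. Call these the *frontier segments*. There are at most $n/m$ of them, since they lead to different leaves of $S$.

We extend the embedding in three steps. Let $\Phi$ be the growing set of new items used in Steps 1 and 2. The counts in those steps show that, throughout,
$$|\Phi|\le\frac{2Ln}m+\frac{6Ln}M+\frac nM\le\frac{9Ln}M\le\frac{\alpha\theta n}{kL}.\tag{4}$$

### Step 1: reach the gates

Treat the frontier segments in turn. Consider an $s$-walk of length $L$ from the image of the top vertex. With probability at least $\theta-L|\Phi|/d-o(1)>0$, it visits a gate, avoids $\Phi$, and repeats no vertex or colour. Use such a walk, up to its first gate, to embed an initial part of the segment. In total this uses at most $2Ln/m$ items.

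Let $q$ be the vertex of $S$ mapped to this gate, and choose a dock $(B,P,\lambda)$ with the gate in $P$. Let $S_q$ be the subtree of $S$ formed by $q$ and its descendants. The trees $S_q$ are disjoint and contain all unembedded edges of $S$. They have at most $n/m$ leaves in total. Below, each $S_q$ uses its own dock.

### Step 2: embed the skeleton apart from some gaps

Along each maximal bare path of $S_q$, start at the first vertex at odd distance from $q$, and mark as many consecutive subpaths of length $\lambda M$ as possible. At most $LM$ edges of each maximal bare path remain unmarked. As $\lambda$ is even, both ends of each marked path are at odd distance from $q$.

Unmark a path if, together with the twigs attached to its interior vertices, it has more than $m$ edges. This happens at most $n/m$ times in total. Call the remaining marked paths *gaps*. There are at most $n/M$ gaps. At most $3(n/m)LM=3Ln/M$ edges of the trees $S_q$ lie outside gaps.

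Embed each $S_q$ from the top down, omitting the edges and interior vertices of gaps. Map vertices at odd distance from $q$ into $B$, and those at even distance into $P$. The bottom end of a gap goes to any unused vertex of $B$. Any other vertex goes to an unused $H$-neighbour of its parent's image, along an edge of unused colour. This is possible by (D1), since $\Phi$ rules out at most $k|\Phi|<2\theta n$ choices.

This step uses at most $6Ln/M+n/M$ items, as claimed in (4).

### Step 3: embed everything else at once

The remaining edges of $T$, of which there are at most $r$, split into *pieces* of two kinds:

* a gap together with the twigs attached to its interior vertices;
* a twig attached to an embedded vertex.

Each piece has at most $m$ edges, and distinct pieces share only vertices that are already embedded.

For each piece separately, we define a random embedding by a sequence of moves. Call an item *forbidden* if it lies in $\Phi$ or was used earlier in the same piece. By (4), the number $f$ of forbidden items always satisfies $f\le|\Phi|+2m\le\theta n$ and $Lf\le\alpha n$.

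1. If the piece contains a gap, take the $M-1$ vertices that divide it into paths of length $\lambda$. Map them one at a time to uniformly random non-forbidden vertices of $B$. Each has at least $\theta n$ choices.
2. Embed these $M$ paths in turn as bridges, each conditioned on its interior vertices and colours not being forbidden. By (D2), the conditioning event has probability at least
$$1-\frac{\lambda f}{r+6\alpha n}\ge\frac{r+5\alpha n}{r+6\alpha n}.$$
So each conditioned bridge adds a $\big(\lambda/(r+5\alpha n),\,2K/n^2\big)$-spread set of items.
3. Embed the twig edges from the top down, each along a uniformly random arc whose new vertex and colour are not forbidden. Since stage $s$ is healthy, each has at least $d-f\ge r+5\alpha n$ choices.

Let $A_j$ be the set of new items used by the $j$th piece. It has at most $2m$ items and avoids everything used before Step 3. There are at most $2m$ moves, and given the past each adds an $(O(1/n),O(1/n^2))$-spread set. Hence $A_j$ is $(K'/n,K'/n^2)$-spread for a constant $K'=K'(\varepsilon,k)$.

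Over all pieces there are at most $n/\ell_0$ moves of the first kind. Moves of the other two kinds use a given item with probability at most $1/(r+5\alpha n)$ per edge embedded. So every item $i$ satisfies
$$\sum_j\mathbb P(i\in A_j)\le\frac1{\theta\ell_0}+\frac r{r+5\alpha n}\le\alpha+\frac1{1+5\alpha}\le1-3\alpha.$$

By Lemma 4, the sets $A_j$ have pairwise disjoint outcomes. The corresponding embeddings of the pieces complete a rainbow embedding of $T$ with its root at $v_0$. This proves Theorem 2, and with it Theorem 1. ∎
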